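\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathbf{D}}\newcommand{\TT}{\mathbb{T}}\newcommand{\LL}{\mathsf{L}}
\newcommand{\Log}{\mathcal{L}og}\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
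\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On pairs of $p$-adic $L$-functions for modular forms at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach two Iwasawa functions $L_p^\sharp(f,T)$ and $L_p^\flat(f,T)$ and a logarithm matrix to every newform $f$ of weight at least two and every prime $p$. This extends a theorem of Sprung, in which the weight is two and $p$ is good. At a supercuspidal prime, we first construct the two unbounded $p$-adic $L$-functions that are to be decomposed. They converge on the whole open unit disc. In weight two, we express their interpolation factors through formal logarithms, and for elliptic curves and $p\geq5$ we write the matrix as an infinite product.
\end{abstract}

\maketitle

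\section{Introduction}

Let $f$ be a newform of weight $k\geq2$ and $p$ a prime. If $p$ is good (prime to the level) and non-ordinary, the twisted critical values of $f$ are interpolated by two power series $L_\alpha$ and $L_\beta$ with unbounded coefficients \cite{AV,Vi}. Pollack \cite{Po} expressed them through two Iwasawa functions when $a_p=0$. For $k=2$, Sprung \cite{Sp} removed this condition by proving
\begin{equation}\label{sprung}
(L_\alpha,L_\beta)=(L_p^\sharp,L_p^\flat)\,\Log_{\alpha,\beta},
\end{equation}
where $L_p^\sharp$ and $L_p^\flat$ have integral coefficients and $\Log_{\alpha,\beta}$ is a limit of polynomial matrices depending only on local data. He also obtained the first column of \eqref{sprung} at good ordinary primes. In arbitrary weight, Lei, Loeffler, and Zerbes \cite{LLZ,LZ} derived such decompositions from Wach modules, and Gajek-Leonard and Lei \cite{GL} gave an explicit matrix for $k\leq p+1$. In all of this work, $p$ is good.

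At a bad prime, the classical construction survives if some twist of $f$ has finite slope \cite{De}. Otherwise $f$ is \emph{supercuspidal} at $p$, and even the left side of \eqref{sprung} is missing. For an elliptic curve and $p\geq5$, this happens when the reduction is potentially supersingular and no quadratic twist has good reduction. The closest results in this case are the following. Rodrigues Jacinto \cite{RJ} constructs a $p$-adic $L$-function on an open subset of weight space containing the sufficiently ramified characters. A preprint of Forr\'as and Lei \cite{FL} develops a plus/minus theory for certain elliptic curves with complex multiplication by $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$.

We remove both hypotheses of \eqref{sprung}, the one on the prime and the one on the weight. The idea is to change the Gauss sum. The classical one is a character sum over the values of the series $1+\pi$ at the points $\pi=\zeta_{p^n}^a-1$. We replace $1+\pi$ by two sections of the $p$-adic differential equation attached to $f$ at $p$.

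Here are the statements. Fix a tame character, and let $\Lambda=\OO[[T]]$, where $\OO$ is the ring of integers of a large enough finite extension $F$ of $\Q_p$. A \emph{critical character} is one of the form $\kappa(x)=\chi^{-1}(x)x^j$, with $\chi$ of finite order and $0\leq j\leq k-2$. Let $\LL(f,\kappa)$ be the algebraic part of $L(f,\chi,j+1)$, normalized in \eqref{Lvalue}. Let $s_1\leq s_2$ be the slopes of $f$ at $p$. They are $\ord_p(\alpha)$ and $\ord_p(\beta)$ at a good prime, and both equal $\frac{k-1}2$ at a supercuspidal one. \textbf{Part 1} proves the following.

\begin{theorem}\label{intro1}
Let $f$ be any newform of weight $k\geq2$, and $p$ any prime.
\begin{enumerate}
\item There are power series $L_1,L_2$ converging on the open unit disc, with $L_i=O(\log_p^{s_i})$, such that
\[L_i(\kappa)=\eps_i(\kappa)\,\LL(f,\kappa)\]
for all critical $\kappa$ outside a finite set. This set is empty when $f$ is supercuspidal at $p$. The vectors $\eps(\kappa)=(\eps_1(\kappa),\eps_2(\kappa))$ are nonzero local constants (Definition \ref{gauss}).
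\item There is a matrix $\Log$ with nonzero determinant, converging on the open unit disc and built from the Galois representation of $f$ at $p$ alone, such that
\[(L_1,L_2)=\bigl(L_p^\sharp(f,T),L_p^\flat(f,T)\bigr)\,\Log\]
for unique $L_p^\sharp(f,T),L_p^\flat(f,T)\in\Lambda$.
\item Up to a left factor in $\GL_2(\Lambda[1/p])$, the matrix $\Log$ is any limit point of a sequence of matrices found by linear algebra from the $\eps(\kappa)$ and from the values of $\Log$ on the finite set in (1).
\end{enumerate}
\end{theorem}

At good non-ordinary primes in weight two, $L_1$ and $L_2$ may be taken to be $L_\alpha$ and $L_\beta$. The new content of the theorem is at the bad primes.

\textbf{Part 2} makes the supercuspidal case explicit in weight two. The abelian variety $A$ of $f$ then acquires supersingular reduction over a finite Galois extension $K$ of $\Q_p$. We may assume that the Frobenius endomorphism of the reduction is multiplication by a power $p^a$. Put $K_m=K(\mu_{p^m})$, and let $\log_f$ be the logarithm of $A$ paired with the differential $\omega_f$ of Section \ref{values}.

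\begin{theorem}\label{intro2}
Let $f$ have weight two and be supercuspidal at $p$. Let $y=(y_m)$ be a sequence of $K_m$-points of the formal group of $A$ whose coordinates are norm-compatible. Then the limit
\[\tau_y(\chi)=\lim_{m\to\infty,\ 2a\mid m}\ p^{-m/2}\sum_{\sigma\in\Gal(K_m/\Q_p)}\chi^{-1}(\sigma)\log_f(\sigma y_m)\]
exists, and a unique power series that is $O(\log_p^{1/2})$ takes the value $\tau_y(\chi)\LL(f,\chi^{-1})$ at every critical $\chi^{-1}$. As functions of $\chi^{-1}$, the $\tau_y$ span the $F$-vector space $\Lambda[1/p]\,\eps_1+\Lambda[1/p]\,\eps_2$.
\end{theorem}

\begin{theorem}\label{intro3}
Let $f$ come from an elliptic curve and be supercuspidal at $p\geq5$. The $\eps(\kappa)$ can be chosen so that for each even $n\geq n_0$, there is a matrix $C_n\in M_2(\OO[T])$ with
\begin{equation}\label{Cn}
\begin{cases}
\eps(\kappa)C_n(\kappa)=p\,\eps(\kappa)&\text{if $1+T$ has order at most $p^n$ at $\kappa$,}\\
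\text{both rows of }C_n(\kappa)\text{ in }\overline{\Q}_p\,\eps(\kappa)&\text{if it has order $p^{n+1}$ or $p^{n+2}$.}
\end{cases}
\end{equation}
Here $n_0$ is a large even integer. For every choice of such matrices, the product
\[B_{n_0}\cdot\frac{C_{n_0}}p\cdot\frac{C_{n_0+2}}p\cdot\frac{C_{n_0+4}}p\cdots,\]
with $B_{n_0}$ as in Theorem \ref{pade}, converges to $\Log$ up to a left factor in $\GL_2(\Lambda[1/p])$.
\end{theorem}

Several of our tools are borrowed. Nakamura \cite{Na} extended Perrin-Riou's theory \cite{PR2} to de Rham representations by means of Berger's differential equation \cite{Be1}, and the character sums \eqref{ev} appear in \cite{RJ}. Lemma \ref{mellin} is a weighted form of an argument in \cite[V.1]{Co} and \cite[\S3.1]{KPX}. The matrix factorization in the Main Lemma was used in another setting by Kedlaya \cite{Ke} and Kisin \cite{Ki}. Pairing with trace-compatible local points goes back to Perrin-Riou \cite{PR1} and Kobayashi \cite{Ko}.

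\subsection{Organization of the paper}
Section 2 defines the Gauss sums and states the main theorem, and Section 3 applies it to a question of Greenberg. Section 4 constructs the logarithm matrix, and Section 5 completes the proof of Theorem \ref{intro1}. Sections 6 and 7 prove Theorems \ref{intro2} and \ref{intro3}.

\subsection{Outlook}
In three respects we obtain less than \cite{Sp} does at good primes. We use Kato's zeta element rather than modular symbols alone. For supercuspidal forms of weight $k>2$, our Gauss sums come from a matrix factorization, and we have no closed formula for them. Finally, outside Theorem \ref{intro3} we describe $\Log$ by limit points rather than by a convergent product. It would be interesting to close these gaps, and to find the functional equation of the pair.

\part{The pair of Iwasawa functions at an arbitrary prime}

\section{Gauss sums and $p$-adic $L$-functions}

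Fix embeddings of $\overline\Q$ into $\C$ and $\overline\Q_p$. Put $h=k-1$, $\Q_{p,n}=\Q_p(\mu_{p^n})$, and $\Gamma=\Gal(\Q_{p,\infty}/\Q_p)=\{\sigma_b:b\in\Z_p^\times\}$. Let $u=1+2p$, $\gamma=\sigma_u$, and $T=\gamma-1$. The tame character is a character $\eta$ of the torsion subgroup of $\Gamma$, and a subscript $\eta$ denotes the $\eta$-eigenspace. A character $\kappa$ extending $\eta$ is identified with the point $T_\kappa=\kappa(\gamma)-1$. The critical characters are then the zeros, all simple, of
\[\ell_h=\prod_{j=0}^{h-1}\log_p\bigl(u^{-j}(1+T)\bigr)=\lim_{n\to\infty}\frac{\omega_n}{p^{hn}},\qquad \omega_n=\prod_{j=0}^{h-1}\Bigl(\bigl(u^{-j}(1+T)\bigr)^{p^n}-1\Bigr).\]

Let $\Lambda_F=\Lambda[1/p]$, and let $\HH\subset F[[T]]$ be the ring of series converging on the open unit disc. Let $\RR_T$ be the ring of Laurent series over $F$ converging on some annulus $0<\ord_p T\leq\rho_0$, and $\BB_T$ the subfield of those with bounded coefficients. The ring $\HH$ is B\'ezout, and
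\[\RR_T=\HH+\BB_T,\qquad\HH\cap\BB_T=\Lambda_F,\qquad\HH^\times=\Lambda_F^\times,\qquad\RR_T^\times=\BB_T^\times.\]
The norms $|\sum a_iT^i|_\rho=\sup|a_i|p^{-i\rho}$ are multiplicative, and log-convex in $\rho$. We say that $G$ has \emph{order $\leq s$} if $|G|_\rho=O(\rho^{-s})$ as $\rho\to0$. This is the meaning of $G=O(\log_p^s)$. Note that $|\ell_h|_\rho\asymp\rho^{-h}$.

We write $\RR_\pi,\BB_\pi$ for the same rings in a second variable $\pi$, and put $t=\log(1+\pi)$. The usual operators $\varphi$, $\psi$, and $\sigma_b$ on $\RR_\pi$ preserve the property of having order $\leq s$.

\subsection{The special values}\label{values}
Let $f^*$ be the conjugate form, $V(f^*)$ its cohomological Galois representation over $F$, and $V=V(f^*)(h)$. Let $\TT\subset V$ be the lattice coming from the integral cohomology of the open modular curve, as in \cite{Ka}. The line $\mathrm{Fil}^0$ of $D_\dR=D_\dR(V)$ is spanned by the class $\omega_f$ of $f^*$. Choose an integral Betti class $\delta$ with $\delta^+$ and $\delta^-$ nonzero, and write the period class of $f^*$ as $\Omega^+\delta^++\Omega^-\delta^-$. For $\kappa=\chi^{-1}x^j$, put
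\begin{equation}\label{Lvalue}
\LL(f,\kappa)=(2\pi i)^{h-1-j}\,\frac{L_{\{p\}}(f,\chi,j+1)}{\Omega^\pm},\qquad\pm=(-1)^{h-1}\eta(-1),
\end{equation}
where the Euler factor at $p$ is omitted.

The $\Lambda_F$-module $H=H^1_\Iw(\Q_p,V)_\eta$ is finitely generated of rank two. Let $H^\circ$ be the image of $H^1_\Iw(\Q_p,\TT)$ in it. Then $H^\vee=\Hom_\Lambda(H^\circ,\Lambda)$ is reflexive, hence free, and we fix a basis $\Col^\sharp,\Col^\flat$. For $z\in H$, let $z_{n,j}$ be its image in $H^1(\Q_{p,n},V(-j))$. Define $\exp^*_\kappa(z)\in\overline\Q_p$ by
\[\sum_{\sigma\in\Gal(\Q_{p,n}/\Q_p)}\chi(\sigma)\,\sigma\exp^*(z_{n,j})=\exp^*_\kappa(z)\,\omega_f\qquad(n\gg0).\]

\begin{theorem}[{Kato \cite[Theorems 12.5 and 12.6]{Ka}}]\label{kato}
There is $z_f\in H$ such that $\exp_\kappa^*(z_f)=\LL(f,\kappa)$ for all critical $\kappa$, and $\Lambda z_f\cap H^\circ$ has finite index in $\Lambda z_f$.
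\end{theorem}

\subsection{The differential equation}
Let $K/\Q_p$ be a finite Galois extension over which $V$ is semistable, $K'$ its maximal unramified subfield, and $K_n=K(\mu_{p^n})$. Let $D=D_{\mathrm{st},K}(V)$, with its actions of $\varphi$, $N$, and $\Gal(K/\Q_p)$. The slopes of $\varphi$ on $D$ are $-s_1$ and $-s_2$, where $0\leq s_1\leq s_2$ and $s_1+s_2=h$. Choose $\alpha_1,\alpha_2\in F$ with $\ord_p\alpha_i=s_i$ and $\alpha_1\alpha_2=p^h$, equal to each other if $s_1=s_2$. By \cite{Sa}, $f$ is supercuspidal at $p$ exactly when $D$ is absolutely irreducible. Put
\[\Delta=\bigl(\mathbf B^\dagger_{\mathrm{rig},K}[\log\pi]\otimes_{K'}D\bigr)^{N=0,\ \Gal(K_\infty/\Q_{p,\infty})}.\]
This is a $(\varphi,\Gamma)$-module of rank two over $\RR_\pi$, independent of the Hodge filtration. Let $\DD^\dagger$ be the \'etale $(\varphi,\Gamma)$-module of $V$ over $\BB_\pi$, and $\DD=\RR_\pi\otimes\DD^\dagger$. We use the following known facts.

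\begin{enumerate}[(A)]
\item (\cite[\S5]{Be1}, \cite[\S\S II--III]{Be2}.) We have $t^h\Delta\subset\DD\subset\Delta$, and $\nabla=\log\gamma/\log u$ maps $\Delta$ into $t\Delta$. There are $\Gamma$-equivariant localization maps $\iota_n$ with values in $\Q_{p,n}[[t]]\otimes D_\dR$, defined on a given element of $\Delta$ for $n\gg0$. They satisfy $\iota_{n+1}\varphi=\iota_n$ and $\iota_n\psi=p^{-1}\Tr\circ\,\iota_{n+1}$. They identify $\Delta/t^h\Delta$ with
\[\varinjlim_m\prod_{n\geq m}\Q_{p,n}[t]/(t^h)\otimes D_\dR,\]
and $\DD/t^h\Delta$ with the same space for $F\omega_f$ in place of $D_\dR$. Saturated $(\varphi,\Gamma)$-submodules of $\Delta$ come from subobjects of $D$.
\item (\cite[II.1.3, III.3.2, IV.2.1]{CC}, \cite[\S4.4]{KPX}.) We have $H=(\DD^\dagger)^{\psi=1}_\eta$ and $\HH\otimes_{\Lambda_F}H=\DD_\eta^{\psi=1}$. For $z\in H$, the coefficient of $t^j$ in $p^{-n}\iota_n(z)$ is $\exp^*(z_{n,j})$.
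\item (\cite[3.1.1, 3.3.2, 4.3.8, 4.4.1]{KPX}.) For a $(\varphi,\Gamma)$-module $M$ of rank $r$ over $\RR_\pi$, the spaces $M^{\varphi=1}$ and $M/(\psi-1)$ are finite-dimensional. The $\HH$-module $(1-\varphi)M_\eta^{\psi=1}$ is free of rank $r$, and any basis of it is an $\RR_T$-basis of $M_\eta^{\psi=0}$.
\end{enumerate}

We fix a basis $d_1,d_2$ of $\Delta$ as follows.

Suppose $N=0$. If $s_1=s_2$, take a lattice in $D$ stable under $\OO$, $\alpha_1\varphi$, and $\Gal(K/\Q_p)$. Tensor it with the valuation ring of $\mathbf B_K^\dagger$ and take invariants under $\Gal(K_\infty/\Q_{p,\infty})$. By Hilbert's Theorem 90, the result is free over the valuation ring of $\BB_\pi$ on a basis $d_1,d_2$ of $\Delta$. If $s_1<s_2$, obtain $d_i$ in this way from the part of slope $-s_i$, using $\alpha_i\varphi$.

Suppose $N\neq0$, so that $s_2=s_1+1$. The part of slope $-s_1$ yields in the same way a vector $d'$, with $\varphi d'=ad'$ and $\sigma d'=b_\sigma d'$, say. Let $d_2$ be the constant multiple of $Nd'$ for which $N$ kills $d_1=d'+p\log\pi\cdot d_2$. Then
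\begin{equation}\label{steinberg}
\begin{aligned}
\varphi d_1&=a\bigl(d_1+\log(\varphi(\pi)/\pi^p)\,d_2\bigr),&\varphi d_2&=p^{-1}a\,d_2,\\
\sigma d_1&=b_\sigma\bigl(d_1+p\log(\sigma(\pi)/\pi)\,d_2\bigr),&\sigma d_2&=b_\sigma d_2.
\end{aligned}
\end{equation}
The first logarithm has integral coefficients. The second has integral derivative and constant term, so its $\rho$-norm is at most $1/\rho$ for $\rho\leq1$.

In every case, write $\varphi d_i=\sum_j\Phi_{ij}d_j$. Then $\Phi\in\GL_2(\BB_\pi)$ and $|\Phi_{ij}|_0\leq p^{s_j}$. The matrices of $\Gamma$ have integral coefficients, apart from the off-diagonal entry in \eqref{steinberg}. If $s_1<s_2$, all these matrices are upper triangular.

\begin{definition}
Put $\|x_1d_1+x_2d_2\|_\rho=\max_i\rho^{s_i}|x_i|_\rho$. An element of $\Delta$ is \emph{moderate} if this stays bounded as $\rho\to0$, that is, if each $x_i$ has order $\leq s_i$. An $\RR_T$-basis $g_1,g_2$ of $\Delta_\eta^{\psi=0}$ is \emph{adapted} if $G_1g_1+G_2g_2$ is moderate exactly when each $G_i\in\RR_T$ has order $\leq s_i$.
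\end{definition}

By the shape of the matrices above, the moderate elements form a $\BB_\pi$-module stable under $\varphi$, $\psi$, and $\Gamma$. The next lemma is proved in Section 4.

\begin{lemma}[Main Lemma]\label{mainlemma}
The $\HH$-module $\mathcal C=(1-\varphi)\Delta_\eta^{\psi=1}$ has a basis $g_1,g_2$ that is adapted.
\end{lemma}

\subsection{The Gauss sums}
Fix such a basis, and choose $\tilde g_i\in\Delta_\eta^{\psi=1}$ with $(1-\varphi)\tilde g_i=g_i$. For $x\in\Delta^{\psi=1}$ and a critical $\kappa=\chi^{-1}x^j$, put
\begin{equation}\label{ev}
\ev_\kappa(x)=p^{-n}\sum_{\sigma\in\Gal(\Q_{p,n}/\Q_p)}\chi(\sigma)\,\sigma\bigl([t^j]\,\iota_nx\bigr)\in\overline\Q_p\otimes_FD_\dR,
\end{equation}
where $[t^j]$ extracts a coefficient. By (A), this is independent of $n\gg0$, and $\ev_\kappa(Gx)=G(\kappa)\ev_\kappa(x)$ for $G\in\HH$. By (B), $\ev_\kappa(z)=\exp_\kappa^*(z)\omega_f$ for $z\in H$.

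Call a critical $\kappa$ \emph{exceptional} if it is an eigencharacter of $\Gamma$ on $\Delta^{\varphi=1}$ or on $t^h\Delta/(\psi-1)$.

\begin{lemma}\label{regular}
There are finitely many exceptional characters, and none if $f$ is supercuspidal at $p$. If $\kappa$ is critical and not exceptional, then $\ev_\kappa$ kills $\Delta^{\varphi=1}$, the vectors $\ev_\kappa(\tilde g_1)$ and $\ev_\kappa(\tilde g_2)$ are independent, and $\exp_\kappa^*\neq0$.
\end{lemma}

\begin{proof}
Finiteness follows from (C). After enlarging $F$, an eigenvector in $\Delta^{\varphi=1}$ spans a submodule of rank one. An eigencharacter in $t^h\Delta/(\psi-1)$ makes $H^2$ of a twist of $\Delta$ nonzero, so by Tate duality \cite{Li} the dual of $\Delta$ has a submodule of rank one. Either way $D$ is reducible, by (A).

Let $\kappa$ be non-exceptional. Some polynomial $P(T)$ with $P(\kappa)\neq0$ kills the $\eta$-parts of both spaces. Hence $\ev_\kappa$ kills $\Delta^{\varphi=1}$. For $M=\Delta$ or $\DD$, the sequence
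\[M^{\psi=1}\to(M/t^h\Delta)^{\psi=1}\to t^h\Delta/(\psi-1)\]
is exact. Multiplying by $P$, we see that the values of $\ev_\kappa$ on the first two terms have the same span. By (A), the middle term consists of all trace-compatible sequences. The span is therefore $\overline\Q_p\otimes D_\dR$ for $M=\Delta$, and $\overline\Q_p\,\omega_f$ for $M=\DD$. Now $\Delta_\eta^{\psi=1}$ is generated over $\HH$ by the $\tilde g_i$ and $\Delta_\eta^{\varphi=1}$, and $\DD_\eta^{\psi=1}$ is generated by $H$. The claims follow.
\end{proof}

\begin{definition}\label{gauss}
The \emph{Gauss sums} at a non-exceptional $\kappa$ are the vectors $\ev_\kappa(\tilde g_i)$. The \emph{interpolation factors} $\eps_i(\kappa)$ and the \emph{$p$-adic $L$-functions} $L_i\in\HH$ are defined by
\[\omega_f=\eps_1(\kappa)\ev_\kappa(\tilde g_1)+\eps_2(\kappa)\ev_\kappa(\tilde g_2),\qquad(1-\varphi)z_f=L_1g_1+L_2g_2.\]
\end{definition}

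If $\chi$ has conductor $p^n$ with $n$ large, we may replace $\tilde g_i$ by $g_i$ in \eqref{ev}, since $\iota_n\varphi\tilde g_i$ has coefficients in $\Q_{p,n-1}$.

\begin{example}
Let $k=2$, and let $p$ be good and non-ordinary, with $\alpha\neq\beta$. Take for $d_1,d_2$ eigenvectors in $D_{\mathrm{cris}}(V)$ with eigenvalues $\alpha^{-1},\beta^{-1}$ and sum $\omega_f$. The classical choice for $g_i$ is the $\eta$-part of $(1+\pi)d_i$. For $\chi$ of conductor $p^n>1$, it gives $\eps_1=p^n/(\alpha^n\tau(\chi))$ and $\eps_2=p^n/(\beta^n\tau(\chi))$, with the usual Gauss sum $\tau(\chi)$. So $(L_1,L_2)=(L_\alpha,L_\beta)$.
\end{example}

\begin{theorem}\label{maintheorem}
There is a matrix $\Log\in M_2(\HH)$, depending only on the local data $\TT|_{G_{\Q_p}}$, $\Col^{\sharp/\flat}$, and $g_1,g_2$, such that the following hold.
\begin{enumerate}[a.]
\item The $i$th column of $\Log$ has order $\leq s_i$. Up to a unit of $\Lambda_F$, we have $\det\Log=r\,\ell_h$, where $r$ is a rational function whose zeros and poles in the disc are exceptional characters.
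\item The series $L_i$ has order $\leq s_i$, and $L_i(\kappa)=\eps_i(\kappa)\LL(f,\kappa)$ for each non-exceptional critical $\kappa$. If $s_i<h$, these properties determine $L_i$.
\item There is a unique $(L_p^\sharp,L_p^\flat)\in\Lambda^{\oplus2}$ with $(L_1,L_2)=(L_p^\sharp,L_p^\flat)\,\Log$.
\end{enumerate}
\end{theorem}

\section{Greenberg's question on common zeros}

Greenberg asked whether $L_\alpha$ and $L_\beta$ share only finitely many zeros. The argument of \cite[\S3]{Sp} now applies in general.

\begin{theorem}
For every $f$ and $p$, the pair $(L_p^\sharp,L_p^\flat)$ is nonzero, and $L_1$ and $L_2$ share only finitely many zeros.
\end{theorem}

\begin{proof}
By theorems of Jacquet--Shalika and Rohrlich \cite[Theorem 13.5]{Ka} and the complex functional equation, $\LL(f,\kappa)=0$ for only finitely many $\kappa$. Since $\eps(\kappa)\neq0$, only finitely many common zeros are critical. In particular, the pair is nonzero. At any other common zero, $\Log$ is invertible, so both Iwasawa functions vanish there. Weierstrass preparation finishes the proof.
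\end{proof}

\section{The logarithm matrix $\Log$}

\subsection{Proof of the Main Lemma}

\begin{lemma}\label{mellin}
The module $\Delta_\eta^{\psi=0}$ has an adapted basis $e_1,e_2$. If $s_1<s_2$, we can arrange that $\RR_Te_2=(\RR_\pi d_2)_\eta^{\psi=0}$.
\end{lemma}

\begin{proof}
Fix a small $\rho_0\leq\frac12$ and put $\gamma_m=\sigma_{1+p^m}$. We claim that for large $m$,
\begin{equation}\label{small}
\|(\gamma_m-1)x\|_\rho\leq p^{-2\rho}\|x\|_\rho\qquad(0<\rho\leq\rho_0).
\end{equation}
Let $w$ be $\gamma_m(\pi)/\pi-1$, or an entry of the matrix of $\gamma_m-1$ other than the off-diagonal one in \eqref{steinberg}. Then $|w|_0\leq1$. For large $m$, we also have $|w|_{\rho_0}\leq p^{-2\rho_0}$, since $\Gamma$ acts continuously. Convexity gives $|w|_\rho\leq p^{-2\rho}$. The excluded entry contributes at most $p^{-1}\rho^{s_2-1}\leq p^{-2\rho}\|d_1\|_\rho$. So \eqref{small} holds for $x=d_i$. It follows for all $x$, because $|(\gamma_m-1)G|_\rho\leq|\gamma_m(\pi)/\pi-1|_\rho|G|_\rho$ for a scalar $G$.

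Next, we have
\[(\gamma_m-1)\bigl((1+\pi)\varphi^mx\bigr)=(1+\pi)\varphi^m(\Theta x),\qquad\Theta=\pi+(1+\pi)(\gamma_m-1).\]
By \eqref{small}, $\Theta$ is invertible on every closed annulus inside $0<\rho\leq\rho_0$, and $\Theta^b-\pi^b$ has operator norm at most $p^{-(b+1)\rho}$ for all $b\in\Z$. Hence the map $\sum G_i(\pi)d_i\mapsto\sum G_i(\Theta)d_i$ differs from the identity by an operator of norm at most $p^{-\rho}<1$. It is therefore a bijection preserving each $\|\cdot\|_\rho$. Put $e_i'=(1+\pi)\varphi^md_i$. We conclude that each element of $(1+\pi)\varphi^m\Delta$ is uniquely $\sum G_i(\gamma_m-1)e_i'$, and that it is moderate exactly when each $G_i$ has order $\leq s_i$.

Finally, let $b$ run through representatives of $(\Z/p^m)^\times$. Each $x\in\Delta^{\psi=0}$ is uniquely $\sum_b\sigma_b((1+\pi)\varphi^mx_b)$, with $x_b=\psi^m((1+\pi)^{-1}\sigma_b^{-1}x)$. So $x$ is moderate exactly when all $x_b$ are. In the same way, each element of the Robba ring $\prod_\eta\RR_T$ of $\Gamma$ is uniquely $\sum_b\sigma_bG_b(\gamma_m-1)$, and has order $\leq s$ exactly when all $G_b$ do. Thus the $\eta$-parts $e_i$ of the $e_i'$ form an adapted basis. If $s_1<s_2$, the whole argument applies to the submodule $\RR_\pi d_2$ as well.
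\end{proof}

\begin{proof}[Proof of the Main Lemma \ref{mainlemma}]
By (C), a basis of $\mathcal C$ has the form $Y\binom{e_1}{e_2}$ with $Y\in\GL_2(\RR_T)$.

Let $s_1=s_2$. We can factor $Y=Y_+Y_b$ with $Y_+\in\GL_2(\HH)$ and $Y_b\in\GL_2(\BB_T)$, cf.\ \cite[\S6]{Ke}. Indeed, $Y$ glues trivial bundles on the open unit disc and on a disc around $\infty$ to a vector bundle on $\mathbb P^1$. By rigid GAGA and Grothendieck's theorem, it is a sum of line bundles. This says that $Y=Y_+\diag(T^b,T^c)Y_-$, with $Y_-$ invertible on the disc around $\infty$, hence bounded. Now $Y_b\binom{e_1}{e_2}$ is a basis of $\mathcal C$, and it is adapted.

Let $s_1<s_2$. By (C) for $\RR_\pi d_2$, there is a nonzero element in $\mathcal C\cap\RR_Te_2$. Divide it by the gcd of its coordinates in $\mathcal C\cong\HH^{\oplus2}$. As $\HH$ is B\'ezout, the result $g_2=de_2$ is part of a basis of $\mathcal C$, with other member $g_1=be_1+ce_2$, say. Since $bd$ is a unit, $b$ and $d$ lie in $\BB_T^\times$. Write $c/d=c_++c_-$ with $c_+\in\HH$ and $c_-\in\BB_T$, and replace $g_1$ by $g_1-c_+g_2$. The transition matrix is now upper triangular and lies in $\GL_2(\BB_T)$. Since $s_1<s_2$, the new basis is adapted.
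\end{proof}

\subsection{Definition of the matrix and its growth}

For $z\in H$, write $(1-\varphi)z=\lambda_1(z)g_1+\lambda_2(z)g_2$. The maps $\lambda_i:H\to\HH$ are $\Lambda_F$-linear, so they kill torsion.

\begin{definition}\label{deflog}
We let $\Log\in M_2(\HH)$ be the matrix for which
\[(\lambda_1(z),\lambda_2(z))=(\Col^\sharp z,\Col^\flat z)\,\Log\qquad\text{for all }z\in H.\]
A \emph{logarithm matrix} is any matrix $U\Log$ with $U\in\GL_2(\Lambda_F)$.
\end{definition}

\begin{lemma}[Growth Lemma]\label{growth}
Each $\lambda_i(z)$ has order $\leq s_i$, and so does the $i$th column of $\Log$.
\end{lemma}

\begin{proof}
Since $(1-\varphi)z\in\DD^\dagger$ and $g_1,g_2$ is adapted, it suffices to show that all elements of $\DD^\dagger$ are moderate. Take a basis of $\DD^\dagger$ whose Frobenius matrix $P$ has $|P^{-1}|_0\leq1$. Write this basis as $Z\binom{d_1}{d_2}$ with $Z\in M_2(\RR_\pi)$. Then $Z=P^{-1}\varphi(Z)\Phi$.

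For small $\rho$, we have $|\varphi(Z)|_{\rho/p}=|Z|_\rho$. By convexity, each $w\in\BB_\pi$ satisfies $|w|_\rho\leq|w|_0\,p^{c\rho}$ for some $c$. Hence $|Z|_{\rho/p}\leq p^{s_2+c\rho}|Z|_\rho$ for some $c$. Iterate this, starting from an interval $[\rho_0/p,\rho_0]$. The terms $c\rho$ have bounded sum, so $Z$ has order $\leq s_2$. If $s_1<s_2$, the first column satisfies $Z_1=P^{-1}\varphi(Z_1)\Phi_{11}$, and the same argument gives order $\leq s_1$.
\end{proof}

\subsection{The values and the determinant}

For critical $\kappa$, let $W_\kappa\subset\overline\Q_p^{\,2}$ be the row space of $\Log(\kappa)$.

\begin{proposition}\label{det}
If $\kappa$ is not exceptional, then
\begin{equation}\label{interp}
\lambda_i(z)(\kappa)=\eps_i(\kappa)\exp_\kappa^*(z)\qquad(z\in H),
\end{equation}
and $W_\kappa$ is the line through $\eps(\kappa)$. Moreover, $\ell_h\Log^{-1}\in M_2(\HH)$, and $\det\Log\in r\,\ell_h\Lambda_F^\times$ with $r=\prod_\kappa(T-T_\kappa)^{1-\dim W_\kappa}$.
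\end{proposition}

\begin{proof}
The element $z-\lambda_1(z)\tilde g_1-\lambda_2(z)\tilde g_2$ lies in $\Delta^{\varphi=1}$. Applying $\ev_\kappa$ and Lemma \ref{regular} gives \eqref{interp}. Since $\exp_\kappa^*\neq0$, it also gives the description of $W_\kappa$.

Up to a constant, $\ell_h$ acts as $\prod_{j<h}(\nabla-j)$. By (A), $\nabla-j$ maps $t^j\Delta$ into $t^{j+1}\Delta$. So $\ell_h\tilde g_i$ lies in $(t^h\Delta)^{\psi=1}_\eta\subset\HH\otimes H$. This gives $X\in M_2(\HH)$ with $X\Log=\ell_h$. Hence $\Log$ is invertible at non-critical points, and at a critical $\kappa$ its elementary divisors vanish to order at most one. The determinant thus vanishes to order $2-\dim W_\kappa$ at $\kappa$. So $\det\Log/(r\ell_h)$ lies in $\HH^\times=\Lambda_F^\times$.
\end{proof}

\section{The two Iwasawa functions $L_p^\sharp(f,T)$ and $L_p^\flat(f,T)$}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
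Part a is contained in Lemma \ref{growth} and Proposition \ref{det}. For part b, apply these to $z_f$ and use Theorem \ref{kato}. For the uniqueness, a series vanishing at almost all critical points becomes divisible by $\ell_h$ after multiplication by a nonzero polynomial. If it has order less than $h$, it is zero.

For part c, put $L_p^\sharp=\Col^\sharp z_f$ and $L_p^\flat=\Col^\flat z_f$. By Theorem \ref{kato}, $T^cz_f\in H^\circ$ for some $c$. So both series become integral after multiplication by $T^c$, and therefore lie in $\Lambda$. They are unique because $\det\Log\neq0$.
\end{proof}

It remains to recover $\Log$ from the interpolation factors. The next statement plays the role of the Tandem Lemma of \cite{Sp}.

\begin{proposition}\label{tandem}
A vector $G=(G_1,G_2)\in\HH^{\oplus2}$ lies in $\Lambda_F^{\oplus2}\Log$ if and only if each $G_i$ has order $\leq s_i$ and $G(\kappa)\in W_\kappa$ for all critical $\kappa$.
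\end{proposition}

\begin{proof}
The conditions are necessary by Lemma \ref{growth}. Conversely, $\Log^{-1}$ has at most simple poles, so $G\Log^{-1}$ is regular at each $\kappa$ with $G(\kappa)\in W_\kappa$. The first row of the adjugate $\adj\Log$ has order $\leq s_2$, and the second has order $\leq s_1$. Since $|\det\Log|_\rho\asymp\rho^{-h}$,
\begin{equation}\label{inverse}
\text{the $i$th row of $\Log^{-1}$ has $\rho$-norm }O(\rho^{s_i}).
\end{equation}
So the entries of $G\Log^{-1}$ are bounded elements of $\HH$.
\end{proof}

Let $n\geq1$ be so large that $\omega_n$ vanishes at the exceptional characters. Put
\[\mathcal M_n=\bigl\{(P_1,P_2)\in\Lambda^{\oplus2}:(\alpha_1^{-n}P_1(\kappa),\alpha_2^{-n}P_2(\kappa))\in W_\kappa\text{ whenever }\omega_n(\kappa)=0\bigr\}.\]
In the supercuspidal case, the conditions are just $P_1(\kappa)\eps_2(\kappa)=P_2(\kappa)\eps_1(\kappa)$.

\begin{theorem}\label{pade}
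The module $\mathcal M_n$ is free on the rows of a matrix $B_n$ with $\det B_n=r\omega_n$. For any such choices, the sequence $B_n\diag(\alpha_1^{-n},\alpha_2^{-n})$ is relatively compact in $M_2(\HH)$, and each of its limit points is a logarithm matrix.
\end{theorem}

\begin{proof}
The quotient $\Lambda^{\oplus2}/\mathcal M_n$ is killed by $\omega_n$ and has no $p$-torsion. So it has projective dimension at most one, and $\mathcal M_n$ is free. There are $2-\dim W_\kappa$ conditions at $\kappa$, so the characteristic ideal of the quotient is $(r\omega_n)$. This gives $B_n$.

Put $U_n=B_n\diag(\alpha_1^{-n},\alpha_2^{-n})\Log^{-1}$ and $\rho_n=p^{1-n}$. The poles of $U_n$ are critical points at which $\omega_n\neq0$. They lie outside the closed disc $\ord_pT\geq\rho_n$. By \eqref{inverse}, $|U_n|_{\rho_n}\leq c$ with $c$ independent of $n$. So the coefficient of $T^b$ in $U_n$ has size at most $c\,p^{b\rho_n}$. By a diagonal argument, every subsequence has a further subsequence that converges, uniformly on closed subdiscs, to a matrix $U$ with $|U|_0\leq c$. Finally, $\det U=r\ell_h/\det\Log$ is a unit of $\Lambda_F$.
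\end{proof}

This completes the proof of Theorem \ref{intro1}. Any logarithm matrix can serve in Theorem \ref{maintheorem}, once it is divided by a power of $p$ depending only on local data.

\part{Explicit formulas at supercuspidal primes in weight two}

In this part, $k=2$ and $f$ is supercuspidal at $p$. Thus $s_1=s_2=\frac12$, no character is exceptional, and $\omega_n=(1+T)^{p^n}-1$. Since $V|_{G_{\Q_p}}$ is absolutely irreducible, $H$ is torsion-free and $H^2_\Iw(\Q_p,\TT)$ is finite.

\section{Gauss sums from the field of norms}

Let $A$ be the abelian variety of $f$, so that $V^*(1)$ is a direct summand of $V_pA\otimes F$. Through this summand, $\omega_f$ defines a linear form on $\Lie A\otimes F$, and $\log_f=\langle\log_A,\omega_f\rangle$. All conjugates of $f$ are supercuspidal at $p$, so $A$ has potentially supersingular reduction. Enlarge $K$ so that $A$ has good reduction over $K$, the residue field has $q=p^{2a}$ elements, and the $q$-Frobenius of the reduction is $[p^a]$. In coordinates on the formal group over $\OO_K$, we then have $[p^a](X)\equiv X^q$ modulo the maximal ideal, coordinate by coordinate.

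By the theory of the field of norms \cite[\S\S2.2, 2.3, 4.2]{Wi}, there are $m_0$ and $\theta>0$ with the following properties for $m\geq m_0$. The extension $K_{m+1}/K_m$ is totally ramified of degree $p$. The norm of an integer $x\in K_{m+1}$ is congruent to $x^p$ modulo $p^\theta$. Every integer of $K_m$ is congruent modulo $p^\theta$ to the $m$th term of a norm-compatible sequence. We take $\theta$ at most the valuation of a uniformizer of $K$.

Let $\mathcal Y$ be the compact set of sequences $(y_m)_{m\geq m_0}$ of $K_m$-points of the formal group with norm-compatible coordinates. We measure valuations in $\Lie A\otimes\overline\Q_p$ using a fixed basis of $\Lie A$. The letter $c$ denotes constants independent of $m$, $n$, and $y$. The lattice $P_n=\log_AA(\Q_{p,n})$ contains all elements of $\Lie A\otimes\Q_{p,n}$ of valuation at least $c$.

\begin{definition}
A \emph{tempered system} is a trace-compatible sequence of elements $x_n\in\Lie A\otimes\Q_{p,n}$, $n\geq1$, such that $p^{\lfloor n/2\rfloor+c}x_n\in P_n$ for some $c$ and all $n$.
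\end{definition}

\begin{lemma}\label{points}
For $y\in\mathcal Y$ and multiples $m\geq\max(n,m_0)$ of $2a$, put
\[x_{n,m}(y)=p^{-m/2}\Tr_{K_m/\Q_{p,n}}\log_Ay_m.\]
The limits $x_n(y)=\lim_mx_{n,m}(y)$ exist and form a tempered system. Every tempered system is a rational multiple of one of these.
\end{lemma}

\begin{proof}
We use two estimates. First, if two points of the formal group are congruent modulo $p^\theta$, the difference of their logarithms has valuation at least $-c$. Second, $\Tr_{K_m/\Q_{p,n}}$ maps integers to integers divisible by $p^{m-n}$, because $\Tr_{\Q_{p,m}/\Q_{p,n}}$ does.

We have $[p^a]y_{m+2a}\equiv y_{m+2a}^q\equiv y_m$ modulo $p^\theta$. Hence
\[x_{n,m+2a}-x_{n,m}=p^{-m/2-2a}\Tr_{K_{m+2a}/\Q_{p,n}}\bigl(p^a\log_Ay_{m+2a}-\log_Ay_m\bigr)\]
has valuation at least $m/2-n-c$. So the limit exists, is continuous in $y$, and satisfies
\begin{equation}\label{error}
\ord_p\bigl(x_n(y)-x_{n,m}(y)\bigr)\geq m/2-n-c.
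\end{equation}
Trace-compatibility is clear. Since $p^{m/2}x_{n,m}\in P_n$, the smallest allowed $m$ in \eqref{error} shows that the system is tempered.

Conversely, let $(x_n)$ be tempered. The residue field of $K_\infty$ is finite, and $[K_m:\Q_{p,m}]$ is constant for large $m$. So there is an integer $b\neq0$ such that, for each large $m$ divisible by $2a$,
\[b\,p^{m/2}x_m=\Tr_{K_m/\Q_{p,m}}\log_AQ_m\]
for some $K_m$-point $Q_m$ of the formal group. Choose $y^{(m)}\in\mathcal Y$ whose $m$th term is congruent to $Q_m$ modulo $p^\theta$. The two estimates and \eqref{error} give
\[\ord_p\bigl(bx_n-x_n(y^{(m)})\bigr)\geq m/2-n-c.\]
Any limit point $y$ of the $y^{(m)}$ then has $x_n(y)=bx_n$ for all $n$.
\end{proof}

Let $\mathcal N$ be the module of $\Lambda_F$-linear maps $\lambda:H\to\HH$ with values of order $\leq\frac12$ such that, at each critical $\kappa$, we have $\lambda(\cdot)(\kappa)=\eps_\lambda(\kappa)\exp_\kappa^*$ for some constant $\eps_\lambda(\kappa)$.

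\begin{lemma}\label{columns}
The maps $\lambda_1,\lambda_2$ form a $\Lambda_F$-basis of $\mathcal N$.
\end{lemma}

\begin{proof}
They lie in $\mathcal N$ by Lemma \ref{growth} and \eqref{interp}. Write $\lambda\in\mathcal N$ as a column vector in the basis $\Col^\sharp,\Col^\flat$. At each critical $\kappa$, it lies in the column space of $\Log(\kappa)$. So $\Log^{-1}\lambda$ has entries in $\HH$, and these are bounded by \eqref{inverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
Put $G_n=\Gal(\Q_{p,n}/\Q_p)$. For $x\in\Lie A\otimes\Q_{p,n}\otimes F$, the Bloch--Kato exponential and the Tate pairing give a $\Gamma$-equivariant map
\[\Pi_n(x):H^1_\Iw(\Q_p,V)\to F[G_n],\qquad z\mapsto\sum_{\sigma\in G_n}(\exp\sigma x,z_{n,0})\,\sigma.\]
Since $\exp^*$ is the transpose of $\exp$, its value at $\kappa=\chi^{-1}$ is
\begin{equation}\label{pairing}
\Bigl(\sum_{\sigma\in G_n}\chi^{-1}(\sigma)\langle\sigma x,\omega_f\rangle\Bigr)\exp_\kappa^*(z).
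\end{equation}
For a tempered system, the elements $\Pi_n(x_n)(z)$ are compatible under projection, and their coefficients have size $O(p^{n/2})$. By \cite{AV,Vi}, such sequences correspond to power series of order $\leq\frac12$. We thus obtain an element $\lambda\in\mathcal N$. For the system $x_n(y)$, the first factor in \eqref{pairing} is $\tau_y(\chi)$. So $\lambda(z_f)$ is the required power series. It is unique because $\frac12<1$.

By Lemmas \ref{points} and \ref{columns}, it remains to show that each $\lambda\in\mathcal N$ comes from an $F$-linear combination of tempered systems. Extend $\lambda$ by zero to the other eigenspaces. At level $n\geq2$, it gives an equivariant map from the $\Gal(\Q_{p,\infty}/\Q_{p,n})$-coinvariants of $H^1_\Iw(\Q_p,\TT)$ to $p^{-\lfloor n/2\rfloor-c}\OO[G_n]$. These coinvariants inject into $H^1(\Q_{p,n},\TT)$ with index at most $\#H^2_\Iw(\Q_p,\TT)$. By Tate duality, the map is given by pairing with a unique class $\xi_n\in H^1(\Q_{p,n},V^*(1))$, and $p^{\lfloor n/2\rfloor+c}\xi_n$ is integral.

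As $\lambda\in\mathcal N$, the class $\xi_n$ is orthogonal to the kernel of $\exp^*$. So $\xi_n=\exp x_n$ for a unique $x_n$, and uniqueness makes the $x_n$ trace-compatible. The Kummer image is saturated in $H^1(\Q_{p,n},T_pA)$, so $p^{\lfloor n/2\rfloor+c}x_n\in P_n\otimes\OO$. Expanding in a $\Z_p$-basis of $\OO$ gives the tempered systems.
\end{proof}

\section{The infinite product in the elliptic curve case}

Now let $A=E$ be an elliptic curve and $p\geq5$. Theorem \ref{intro3} is a local statement, and a change of lattice alters $\Log$ only by a left factor in $\GL_2(\Lambda_F)$. So we may replace $E$ by a curve isogenous to it over $\Q_p$, and take $\TT=T_pE\otimes\OO$.

Let $v>0$ be the valuation of the Hasse invariant of the good model over $\OO_K$, truncated at $1$. If $v<\frac12$, then $E$ has a canonical subgroup. It is stable under $G_{\Q_p}$, being defined by valuations. By \cite[Theorem 3.10.7]{Kz}, dividing by it replaces $v$ by $pv$ if $v<\frac1{p+1}$, and otherwise by a number that is at least $1-v$. After finitely many steps, $v\geq\frac12$. Then
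\begin{equation}\label{multp}
\ord_p([p]X)\geq\min\bigl(1+\ord_pX,\ \tfrac12+p\ord_pX,\ p^2\ord_pX\bigr),
\end{equation}
and the linear term of $[p]$ dominates on the disc $\ord_pX>\frac1{2(p-1)}$. So the formal logarithm $\log$ of the good model maps this disc isometrically onto itself.

\begin{lemma}\label{killed}
For large $n$, we have $T^{p^{n+2}-2p^n}P_{n+3}\subset pP_{n+3}$.
\end{lemma}

\begin{proof}
Below, $o(1)$ refers to $n\to\infty$ and is uniform in everything else. Let $\zeta$ be a primitive $p^{n+3}$th root of unity. For large $n$, the element $\gamma'=\gamma^{p^n}$ extends to a generator of $\Gal(K_{n+3}/K_{n+1})$, and $\gamma'\zeta=\xi\zeta$ with $\xi$ of order $p^2$. The different of $K_{n+3}/K_{n+1}$ has valuation $2+o(1)$ by \cite[\S3.1]{Ta}. So the conductor of the order $\OO_{K_{n+1}}[\zeta]$ has valuation $o(1)$. Hence each $b\in K_{n+3}$ can be written as
\begin{equation}\label{expand}
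b=\sum_{0\leq i<p^2}b_i\zeta^i,\qquad b_i\in K_{n+1},\quad\ord_pb_i\geq\ord_pb-o(1).
\end{equation}
In particular, $\gamma'$ acts trivially on $\OO_{K_{n+3}}$ modulo an ideal of valuation $\frac1{p(p-1)}-o(1)$.

Let $x\in E(\Q_{p,n+3})$ and $b=\log x$. Then $Q=\gamma'x-x$ lies in the formal group, with valuation at least $\frac1{p(p-1)}-o(1)$. By \eqref{multp}, $\ord_p([p]Q)\geq\frac12+\frac1{p-1}-o(1)$. Therefore
\[\ord_p\bigl((\gamma'-1)b\bigr)=\ord_p(\log[p]Q)-1\geq\tfrac1{p-1}-\tfrac12-o(1).\]
Apply \eqref{expand} to $(\gamma'-1)b=\sum b_i(\xi^i-1)\zeta^i$. As $\ord_p(\xi^i-1)\leq\frac1{p-1}$ for $i\neq0$, we get $\ord_pb_i\geq-\frac12-o(1)$ for $i\neq0$.

Consider the polynomial
\[\nu(X)=\frac{1+X+\dots+X^{p^2-1}-p^2}{X-1}-\binom{p^2}2\equiv(X-1)^{p^2-2}\pmod p.\]
It has $\nu(1)=0$, and $\ord_p\nu(\xi^i)\geq2-\frac1{p-1}$ for $i\neq0$. So $p^{-1}\nu(\gamma')b$ has valuation at least $\frac12-\frac1{p-1}-o(1)$. This exceeds $\frac1{2(p-1)}$ because $p\geq5$. It is thus the logarithm of a unique point of the disc above. That disc is stable under $G_{\Q_p}$, so by uniqueness the point is defined over $\Q_{p,n+3}$. Hence $\nu(\gamma')P_{n+3}\subset pP_{n+3}$, and $\nu(\gamma')\equiv T^{p^{n+2}-2p^n}$ modulo $p$.
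\end{proof}

Let $M_n\subset H^\vee$ consist of the maps that are proportional to $\exp_\kappa^*$ at each zero $\kappa$ of $\omega_n$. As in Theorem \ref{pade}, $M_n$ is free on the columns of a matrix $R_n$ with $\det R_n\in\omega_n\Lambda^\times$.

\begin{lemma}\label{step}
For large $n$, we have $M_{n+2}\subset pM_n+\omega_nH^\vee$.
\end{lemma}

\begin{proof}
Let $S_m\subset\Hom_\Lambda(H^\circ,\Lambda/\omega_m)$ be cut out by the conditions defining $M_m$. It contains $M_m/\omega_mH^\vee$ with index at most $\#\mathrm{Ext}^1_\Lambda(H^\circ,\Lambda)$, which is finite since $H^\circ$ is torsion-free. By the duality argument in the proof of Theorem \ref{intro2}, it also contains the image $S_m'$ of $P_{m+1}\otimes\OO$ under $\Pi_{m+1}$ with bounded index. So a fixed power $T^c$ maps $S_m$ into both submodules.

The map $\Pi_{m+1}$ carries the action of $\gamma$ to that of $\gamma^{-1}$, which changes $T$ only by a unit. So Lemma \ref{killed} also holds for $S_{n+2}'$. For $\lambda\in M_{n+2}$, we deduce
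\[T^{2c+p^{n+2}-2p^n}\lambda\in(p,\omega_{n+2})H^\vee=(p,T^{p^{n+2}})H^\vee.\]
Once $p^n\geq2c$, this gives $\lambda\in(p,T^{p^n})H^\vee=(p,\omega_n)H^\vee$. Write $\lambda=p\lambda'+\omega_n\lambda''$. Then $p\lambda'\in M_n$, and so $\lambda'\in M_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro3}]
Let $n$ be large and even, and write $R_{n+2}=R_nC_n$ with $C_n\in M_2(\Lambda)$. By Lemma \ref{step}, $R_{n+2}=pR_nU+\omega_nQ$ with $U,Q\in M_2(\Lambda)$. In particular $R_{n+2}(0)=pR_n(0)U(0)$. So we can choose $n_0$ with $R_n(0)\equiv0$ modulo $p^2$ for even $n\geq n_0$. Then $C_n=pU+\omega_nR_n^{-1}Q$ has $C_n(0)\equiv pU(0)$ modulo $p^2$. But $\det C_n$ is a unit times $\omega_{n+2}/\omega_n$, whose constant term is $p^2$. Hence $U\in\GL_2(\Lambda)$. Changing the bases successively, we arrange that
\begin{equation}\label{Rn}
R_{n+2}\equiv pR_n\pmod{\omega_n}.
\end{equation}

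The matrices $p^{-n/2}R_n$ now converge to a matrix $X$ of order $\leq\frac12$, with $X\equiv p^{-n/2}R_n$ modulo $\omega_n$. Its columns lie in $\mathcal N$, and $\det X\in\ell_1\Lambda^\times$ since $\Lambda^\times$ is compact. By Lemma \ref{columns}, $X\in\Log\cdot\GL_2(\Lambda_F)$. So after changing the adapted basis $g_1,g_2$, we have $X=\Log$.

At a zero $\kappa$ of $\omega_n$, the rows of $R_n(\kappa)$ then span the line through $\eps(\kappa)$, and $R_nC_n=pR_n$ there. At the other zeros of $\omega_{n+2}$, the matrix $R_n$ is invertible and $C_n=R_n^{-1}R_{n+2}$. So $C_n$ satisfies \eqref{Cn}, and so does its remainder modulo $\omega_{n+2}$, which is a polynomial matrix.

Now let $C_n$ be any integral solutions of \eqref{Cn}. The first condition says that $R_n(C_n-p)\equiv0$ modulo $\omega_n$. Hence
\[C_n=p+\adj(R_n)\,Q_n\qquad\text{with }Q_n\in M_2(\Lambda).\]
For $n\geq i$, we have $|\omega_n|_{\rho_i}\leq c\,p^{i-n}$, where $\rho_i=p^{1-i}$. Induction with \eqref{Rn} gives $|R_n|_{\rho_i}\leq c\,p^{(i-n)/2}$. Therefore $|C_n/p-1|_{\rho_i}\leq c\,p^{(i-n)/2}$, while always $|C_n/p|_{\rho_i}\leq p$. So the product converges, and its $\rho_i$-norm is $O(p^{i/2})$. Thus it has order $\leq\frac12$.

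By \eqref{Cn} and the definition of $B_{n_0}$, its rows lie in $W_\kappa$ at every critical $\kappa$. Proposition \ref{tandem} shows that it equals $U\Log$ for some $U\in M_2(\Lambda_F)$. Finally, $\det C_n$ is divisible by $\omega_{n+2}/\omega_n$, and $C_n(0)\equiv p$ modulo $p^2$, so the quotient is a unit of $\Lambda$. The determinant of the product therefore lies in $\ell_1\Lambda_F^\times$, and $U$ is invertible.
\end{proof}

\end{document}
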